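\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{N}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\hh}{\hat{h}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
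\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Quasi-integral points on quadratic twists]{Almost all quadratic twists of an abelian variety have no quasi-integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Siegel and Mahler, all but finitely many rational points $P$ on an abelian variety lie at distance at least $\exp(-\ve\hh(P))$ from a given algebraic point. For any abelian variety over any number field, and any $\ve>0$, we show that on almost all quadratic twists there are no exceptions of infinite order. For almost all twists of an elliptic curve over $\Q$, it follows unconditionally that the numerator and denominator of every non-torsion point have nearly the same number of digits, that there are no non-trivial $S$-integral points, and that every term of every elliptic divisibility sequence has a primitive divisor. The proof uses Ramsey theory to find a cube of twists whose Kummer cocycles satisfy relations of the kind discovered by Smith. These relations are then combined with Liouville's inequality or with Roth's lemma, depending on the heights of the points.
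\end{abstract}

\subjclass[2020]{11G10 (11G05, 11G50, 11J68)}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be the elliptic curve $y^2=x^3+ax+b$, where $a,b\in\Z$. This paper asks how close a rational point on a typical member of the family
\[
E_D:y^2=x^3+aD^2x+bD^3
\]
can come to being integral. Here $D$ belongs to the set $\cD$ of square-free integers, and we put $\cD(N)=\{D\in\cD:|D|\leq N\}$. The points of $E_D[2]$ are regarded as trivial.

Conjectures of Granville \cite{Granville} suggest that few twists have a non-trivial integral point. Chan \cite{Chan} proved that these twists have density zero for the congruent number curve. For general $E$, Browning and Chan \cite{BC} showed that their number in $\cD(N)$ is $\gg N^{1/2}$ and $\ll N(\log N)^{-1/8+\ve}$, with $\frac13$ in place of $\frac18$ when $E(\Q)[2]=0$. For curves with exactly one rational point of order $2$, their upper bound may require a weak form of the Hall--Lang conjecture. Choi \cite{Choi} has removed this hypothesis for the twists of analytic rank one. Thus density zero also follows from Goldfeld's conjecture, a proof of which has been announced in \cite{Goldfeld}.

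The finiteness of $E_D(\Z)$ is only a small part of what Siegel and Mahler proved. Write $x(P)=X/Z$ in lowest terms, with $Z>0$. For a finite set $S$ of primes, let $[m]_S$ be the largest divisor of a non-zero integer $m$ that has no prime factor in $S$. Their theorem says that, for each $\ve>0$, both $[X]_S$ and $[Z]_S$ exceed $\max\{|X|,Z\}^{1-\ve}$ for all but finitely many $P\in E_D(\Q)$. (See \cite[Section~IX.3]{AEC}.) We refer loosely to the exceptions as \emph{quasi-integral} points.

Quantitative versions of Siegel's theorem, such as \cite{SilQ}, bound the number of exceptions but do not show that there are none. Linear forms in elliptic logarithms can exclude large multiples of a generator, but not the generator itself. The arguments in \cite{BC,Chan} make essential use of integrality, and do not apply to a point with $Z$ of size $|X|^{1/2}$, say. We shall prove that a typical twist has no non-trivial exceptions at all.

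Call a subset of $\cD$ \emph{sparse} if, for some constant $c$, it has
\begin{equation}\label{eq:sparse}
O\left(\frac{N(\log\log N)^{c}}{\log N}\right)
\end{equation}
elements in $\cD(N)$, as $N\to\infty$.

\begin{theorem}\label{t:ell}
Let $S$ be a finite set of primes and let $\ve>0$. For all $D\in\cD$ outside a sparse set, every point $P\in E_D(\Q)\setminus E_D[2]$ satisfies $X\neq0$ and
\[
\min\{[X]_S,[Z]_S\}\geq |D|\cdot\max\{|X|,Z\}^{1-\ve}.
\]
\end{theorem}

This is a special case of a result about abelian varieties. Let $F$ be a number field of degree $d$, with absolute Galois group $G_F$. Let $A/F$ be an abelian variety of dimension $g\geq 1$. We embed $A$ in $\PP^M$ by a symmetric line bundle, so that the origin is $0=(1:0:\dots:0)$. Let $h$ be the absolute logarithmic Weil height and let $\hh=h+O(1)$ be the canonical height. For each place $v$ of $F$ we fix an extension of $v$ to $\Fb$, with $|\cdot|_v$ normalised to extend one of the usual absolute values on $\Q$. The $v$-adic distance between two points is
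\[
\delta_v(\mathbf{x},\mathbf{y})=\frac{\max_{i,l}|x_iy_l-x_ly_i|_v}{\max_i|x_i|_v\,\max_i|y_i|_v}.
\]

Let $\cX$ be the set of continuous homomorphisms $\chi:G_F\to\{\pm1\}$, and let $q(\chi)$ be the norm of the product of the prime ideals at which $\chi$ ramifies. The set $\cX(N)=\{\chi\in\cX:q(\chi)\leq N\}$ has $\asymp N$ elements. We call a subset of $\cX$ sparse if its intersection with $\cX(N)$ satisfies \eqref{eq:sparse}. The group of $F$-rational points on the twist of $A$ by $\chi$ is
\[
A^\chi=\{P\in A(\Fb):\sigma P=\chi(\sigma)P\text{ for all }\sigma\in G_F\}.
\]
The following is our main result.

\begin{theorem}\label{t:main}
Let $v$ be a place of $F$, let $\alpha\in A(\Fb)$ and let $\ve>0$. For all $\chi\in\cX$ outside a sparse set, every point $P\in A^\chi$ of infinite order satisfies
\[
\delta_v(P,\alpha)\geq q(\chi)\exp\big(-\ve\hh(P)\big).
\]
\end{theorem}

The exponent $c$ and the implied constant may depend on all of the data. For a single twist, the same inequality with finitely many exceptions is the approximation theorem in \cite[Section~7.3]{Serre}. The factor $q(\chi)$ makes the result insensitive to the choice of model for the twist. It also shows that $\hh(P)\geq\ve^{-1}\log q(\chi)$. For elliptic curves over $\Q$, Le Boudec \cite{LB} proved a bound of this shape with a fixed constant, and conjectured that much more is true. Applications of Theorem~\ref{t:main} are collected in Section~\ref{s:app}.

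The theorem has two limitations. It says nothing about twists with few prime factors, which is the reason for the shape of \eqref{eq:sparse}. In particular, we do not approach the exponent $\frac12$ that is predicted for integral points in \cite{BC}. Moreover, the target $\alpha$ is a point, and not a general subvariety as in the work of Faltings \cite{Faltings}.

\medskip

We now describe the proof. Suppose that many twists have a point $P_\chi$ that is very close to $\alpha$. As in Siegel's argument, we fix a large integer $n=2^j$ and write $P_\chi=nR_\chi$. This divides the height by $n^2$ without spoiling the approximation. Siegel then uses the weak Mordell--Weil theorem to place infinitely many of the divided points in one number field. That step is not available here, since each twist may supply only one point.

Instead we compare different twists. Ramsey theory produces a cube of $2^k$ of them, which over $\Q$ has the form $D_0p_{1,u_1}\cdots p_{k,u_k}$ for $u\in\{0,1\}^k$, on which the Kummer cocycles of the points $R_u$ take matching values on a set of generators of the Galois group. This forces the value of the cocycle at every element of $G_F$ to be a polynomial in $u$ of degree at most $j$. The idea that cocycles on a cube of twists are related modulo high powers of $2$, and the use of Ramsey theory in this setting, are due to Smith \cite[Sections~2--4]{Smith}, who applied them to the distribution of Selmer groups. In Sections~\ref{s:cubes} and~\ref{s:comb} we prove the form of the relations that we need. It requires neither character sums nor the Chebotarev density theorem.

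Our contribution is to use these relations as a substitute for the weak Mordell--Weil theorem. By the canonical Ramsey theorem, we may suppose that the heights on the cube are either all comparable or all widely separated. In the first case, which is treated in Section~\ref{s:level}, we sum the points $R_u$ over a face of dimension $j+1$. Points on different twists are orthogonal, so this sum has small positive height. Yet at least half of its conjugates are very close to the origin, which contradicts Liouville's inequality. In the second case, which is treated in Section~\ref{s:spread}, the conjugates of the tuple $(R_u)$ cluster around only $\exp(o(2^k))$ points. This is few enough for Roth's method to work in $2^k$ variables.

\section{Consequences for elliptic curves}\label{s:app}

We record three applications, and deduce them and Theorem~\ref{t:ell} from Theorem~\ref{t:main}. Let $E_D^*(\Z_S)$ be the set of $S$-integral points on $E_D$ that do not lie in $E_D[2]$. The first result requires no hypothesis on the $2$-torsion of $E$.

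\begin{theorem}\label{t:int}
For any finite set $S$ of primes, the set of $D\in\cD$ with $E_D^*(\Z_S)\neq\varnothing$ is sparse. Moreover, for any fixed integer $k\geq1$ and any $\ve>0$, we have
\[
\frac{1}{\#\cD(N)}\sum_{D\in\cD(N)}\#E_D^*(\Z)^k\ll(\log N)^{-1+\ve}.
\]
\end{theorem}

For $P\in E_D(\Q)$ of infinite order, let $Z_m$ be the denominator of $x(mP)$. A \emph{primitive divisor} of $Z_m$ is a prime factor that divides no earlier term. Silverman \cite{SilW} proved that all but finitely many terms have one. Uniform bounds for the exceptional terms in families of twists are studied in \cite{EMW,IS}.

\begin{theorem}\label{t:prim}
For all $D\in\cD$ outside a sparse set, every $P\in E_D(\Q)$ of infinite order and every $m\geq1$, the term $Z_m$ has a primitive divisor.
\end{theorem}

The last application concerns all integral points over a quadratic field, whether or not they come from a twist. Questions of this type have been raised by Khawaja and Siksek~\cite{KS}.

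\begin{theorem}\label{t:imag}
For all negative $D\in\cD$ outside a sparse set, every solution of $y^2=x^3+ax+b$ in the ring of integers of $\Q(\sqrt D)$ lies in $\Z^2$.
\end{theorem}

\subsection{Preliminaries}
Let $v$ be a place of $F$, and regard $\Fb$ as a subfield of an algebraic closure of $F_v$. Since $F_v$ has finitely many quadratic extensions, there is a finite extension $\Omega/F_v$ such that $A^\chi\subset A(\Omega)$ for all $\chi$. We always take $\Omega$ large enough that $A(\Omega)$ contains the finitely many fixed algebraic points under discussion. Put
\[
\|P\|_v=\delta_v(P,0)=\frac{\max_{i\geq1}|x_i|_v}{\max_{i\geq0}|x_i|_v}\leq1,
\]
for $P=(x_0:\dots:x_M)$. The group $A(\Omega)$ is a compact analytic group, and $\delta_v$ is locally comparable to the distance in any chart. Analytic maps are Lipschitz on compact sets, and so
\begin{equation}\label{eq:lip}
\delta_v(P,P')\asymp\|P-P'\|_v,\qquad \|P\pm P'\|_v\ll\|P\|_v+\|P'\|_v,
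\end{equation}
for $P,P'\in A(\Omega)$.

In the rest of this section $F=\Q$ and $A=E$, embedded by $(y:x:1)$. Thus $\hh(P)=\frac32h(x(P))+O(1)$. If $\chi_D$ is the character of $\Q(\sqrt D)$, then $|D|\leq q(\chi_D)\leq2|D|$, and
\[
\iota(x,y)=\left(\frac xD,\frac{y}{D\sqrt D}\right)
\]
defines an isomorphism $E_D(\Q)\to E^{\chi_D}$. We put $\kappa(P)=\frac23\hh(\iota P)$. By Northcott's theorem, $E$ has finitely many torsion points of degree at most $2$. Hence every torsion point of $E^{\chi_D}$ lies in $E[2]$ once $|D|$ is large.

\begin{lemma}\label{l:size}
Let $S$ be a finite set of primes and let $\eta>0$. For all $D\in\cD$ outside a sparse set, every $P\in E_D(\Q)\setminus E_D[2]$ satisfies $X\neq0$ and $\log|D|\leq\eta\kappa(P)$, and each of
\[
\log|X|,\quad\log Z,\quad\log[X]_S,\quad\log[Z]_S
\]
lies between $(1-\eta)\kappa(P)$ and $(1+\eta)\kappa(P)$.
\end{lemma}

\begin{proof}
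Put $S'=S\cup\{\infty\}$. We apply Theorem~\ref{t:main}, with a small $\ve$, for each $v\in S'$ and each $\alpha\in\{0,(0,\pm\sqrt b)\}$. Suppose that $|D|$ is large and that $D$ avoids the resulting sparse sets. Write $x=x(P)$ and $H=\hh(\iota P)$. Taking $\alpha=0$ gives $\log|D|\leq\ve H$. In particular $H$ is large.

The points $\alpha$ are the zeros and poles of the $x$-coordinate on $E$, and their multiplicities are at most $2$. Hence $x\neq0$ and
\[
\big|\log|x/D|_v\big|\leq2\max_\alpha\log\frac1{\delta_v(\iota P,\alpha)}+O(1)\leq2\ve H+O(1),
\]
for $v\in S'$. Therefore $|\log|x|_v|\leq3\ve H+O(1)$ for these $v$. We also have $h(x)=\frac23H+O(\ve H+1)$. Now
\[
h(x)-\sum_{v\in S'}\log^+|x|_v=\log[Z]_S\leq\log Z\leq h(x),
\]
and the same holds with $1/x$ and $|X|$ in place of $x$ and $Z$. The lemma follows if $\ve$ is small enough in terms of $\eta$ and $S$.
\end{proof}

\subsection{Proofs of the applications}

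\begin{proof}[Proof of Theorems~\ref{t:ell} and~\ref{t:int}]
For Theorem~\ref{t:ell} we may assume that $\ve<1$, and it suffices to take $\eta=\ve/3$ in Lemma~\ref{l:size}. An $S$-integral point has $[Z]_S=1$, so the first part of Theorem~\ref{t:int} follows. By \cite[Theorem~2.4]{BC}, a bound $O(N(\log N)^{-\theta})$ for the number of $D\in\cD(N)$ with $E_D^*(\Z)\neq\varnothing$ implies the bound $O((\log N)^{-\theta+\ve})$ for each fixed moment. We may take any $\theta\in(0,1)$.
\end{proof}

\begin{remark}
Let $E$ be a short Weierstrass curve over any number field $F$, and let $S$ be a finite set of places that contains the infinite ones. If $0\neq P\in E^\chi$ and $q(\chi)x(P)$ is $S$-integral, then
\[
\hh(P)\ll1+\log q(\chi)+\sum_{v\in S}\log\frac1{\|P\|_v}.
\]
By Theorem~\ref{t:main}, only a sparse set of twists can have such a point of infinite order.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:prim}]
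Apply Lemma~\ref{l:size} with $S=\{2\}$ and $\eta=\frac1{10}$, and assume that $|D|\geq2$. Then $\kappa(P)>6$. Let $p$ be an odd prime. By the theory of the formal group \cite[Chapters~IV and~VII]{AEC}, the indices $m$ with $p\mid Z_m$ are the multiples of a single integer. For such $m$ we have $v_p(Z_{\ell m})=v_p(Z_m)+2v_p(\ell)$. If $Z_m$ has no primitive divisor, it follows that $[Z_m]_S$ divides $\prod_{\ell\mid m}\ell^2Z_{m/\ell}$, where $\ell$ runs over primes. Since $\sum_\ell\ell^{-2}<\frac12$, we obtain
\[
\tfrac9{10}m^2\kappa(P)\leq2\log m+\tfrac{11}{20}m^2\kappa(P).
\]
This is false for every $m\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:imag}]
Let $P=(x,y)$ be a solution that is not in $\Z^2$. Then $h(x)=\log^+|x|$, so that $\|P\|_\infty\ll\exp(-\frac13\hh(P))$. The same holds for the complex conjugate $\overline P$. The point $P'=P-\overline P$ belongs to $E^{\chi_D}$ and has $\hh(P')\leq4\hh(P)$. Hence \eqref{eq:lip} gives
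\[
\|P'\|_\infty\ll\exp\big(-\tfrac1{12}\hh(P')\big).
\]
By Theorem~\ref{t:main}, the point $P'$ is torsion unless $D$ lies in a sparse set. If $P'$ is torsion and $|D|$ is large, then $2P'=0$ and so $2P\in E(\Q)$. But then $\Q(\sqrt D)=\Q(P)$ is unramified at all odd primes of good reduction, which leaves finitely many $D$.
\end{proof}

\section{Cubes of twists}\label{s:cubes}

\subsection{Preliminaries}
Fix a finite set $\Sigma$ of places of $F$, containing the infinite places and those above $2$, such that the closure of $A$ in $\PP^M$ over the ring of $\Sigma$-integers is an abelian scheme. For each prime $\fp\notin\Sigma$, our chosen extension of $\fp$ to $\Fb$ determines a reduction map on $A(\Fb)$ and an inertia group in $G_F$. We fix an element $\tau_\fp$ of this inertia group that topologically generates its tame quotient.

Thus $\chi\in\cX$ ramifies at $\fp\notin\Sigma$ if and only if $\chi(\tau_\fp)=-1$. Let $\fd_\chi$ be the product of these primes. Then $\Nm\fd_\chi\leq q(\chi)\ll\Nm\fd_\chi$. Only $O(1)$ characters share a value of $\fd_\chi$, since the ratio of two of them is unramified outside $\Sigma$.

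Let $d\sigma$ be the Haar probability measure on $G_F$, and let $d_v$ be the local degree of $F$ at $v$.

\begin{lemma}[Liouville's inequality]\label{l:liou}
For $y\in\Fb^{\times}$ and non-zero $Q\in A(\Fb)$, we have
\[
\sum_vd_v\int_{G_F}\log^+\frac1{|\sigma y|_v}\,d\sigma= d\,h(y),\qquad
\sum_vd_v\int_{G_F}\log\frac1{\|\sigma Q\|_v}\,d\sigma\leq d\,h(Q).
\]
All the integrands are non-negative.
\end{lemma}

\begin{proof}
The first formula is the identity $h(1/y)=h(y)$. For the second, scale the coordinates of $Q$ so that $x_i=1$ for some $i\geq1$. Then $1/\|\sigma Q\|_v\leq\max_l|\sigma x_l|_v$, and the claim follows from the definition of $h(Q)$.
\end{proof}

\begin{lemma}\label{l:ram}
Let $\fa$ be a square-free ideal coprime to $\Sigma$. Let $Q$ be a point of infinite order that is defined over a compositum of quadratic extensions of $F$. Suppose that $\tau_\fp\sigma Q=-\sigma Q$ for all $\fp\mid\fa$ and all $\sigma\in G_F$. Then
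\[
\log\Nm\fa\leq8d\,\hh(Q)+O(1).
\]
\end{lemma}

\begin{proof}
Let $\fp\mid\fa$. Inertia does not change the reduction of a point, so $2\sigma Q=\sigma Q-\tau_\fp\sigma Q$ reduces to $0$. Hence $\|2\sigma Q\|_\fp<1$. The ramification index of the odd prime $\fp$ in a compositum of quadratic extensions is at most $2$. Therefore $d_\fp\log(1/\|2\sigma Q\|_\fp)\geq\frac12\log\Nm\fp$. Now apply Lemma~\ref{l:liou} to $2Q$.
\end{proof}

In particular, any $P\in A^\chi$ of infinite order satisfies
\begin{equation}\label{eq:lower}
\log q(\chi)\leq8d\,\hh(P)+O(1).
\end{equation}

\subsection{Generators for the Galois group}
Fix $j\geq1$, and put $n=2^j$ and $L=F(A[n])$. Reduction modulo $\fp\notin\Sigma$ is injective on $A[n]$, and so $L/F$ is unramified outside $\Sigma$.

\begin{lemma}\label{l:gen}
There is a finite set $\Gamma\subset G_F$ with the following property. If $K/F$ is a finite Galois extension that contains $L$, and $[K:L]$ is a power of $2$, then $\Gal(K/F)$ is generated by the images of $\Gamma$ and of the elements $\tau_\fp$ for $\fp\notin\Sigma$.
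\end{lemma}

\begin{proof}
Let $L'$ be the compositum of the quadratic extensions of $L$ that are unramified outside $\Sigma$. This is a finite Galois extension of $F$. We take any finite set $\Gamma$ that maps onto $\Gal(L'/F)$. On enlarging $K$ we may assume that $L'\subset K$.

Put $G=\Gal(K/F)$ and $U=\Gal(K/L)$. Let $G_0$ be the subgroup generated by the given elements, and let $U_0=G_0\cap U$. Then $G=G_0U$, so it suffices to prove that $U_0=U$. Let $K'$ be the compositum of the quadratic extensions of $L$ inside $K$. Then $V=\Gal(K'/L)$ is the Frattini quotient of the $2$-group $U$. By Burnside's basis theorem, it suffices to prove that the image $V_0$ of $U_0$ is all of $V$.

The subgroup $V_0$ is stable under conjugation by $G_0$, and $U$ acts trivially on $V$. Hence $V_0$ is stable under $G$. For $\fp\notin\Sigma$, the inertia group at $\fp$ lies in $U$. It is therefore tame, and is generated by $\tau_\fp\in U_0$. It follows that $V_0$ contains every inertia subgroup of $V$ at a prime outside $\Sigma$. These subgroups generate $\Gal(K'/L')$. Since $V_0$ also maps onto $\Gal(L'/L)$, we have $V_0=V$.
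\end{proof}

\subsection{Relations between the cocycles}
A \emph{marking} of $\chi\in\cX$ is a point $R\in A(\Fb)$ such that $P=nR$ lies in $A^\chi$ and has infinite order. Its cocycle is
\[
\psi(\sigma)=\sigma R-\chi(\sigma)R\in A[n].
\]
A direct calculation gives
\begin{equation}\label{eq:cocycle}
\psi(\sigma\sigma')=\chi(\sigma')\psi(\sigma)+\sigma\psi(\sigma').
\end{equation}
If $\fp\notin\Sigma$ does not divide $\fd_\chi$, then $\psi(\tau_\fp)=\tau_\fp R-R$ is an $n$-torsion point that reduces to $0$. Hence
\begin{equation}\label{eq:unram}
\chi(\tau_\fp)=1\quad\text{and}\quad\psi(\tau_\fp)=0
\end{equation}
for all such $\fp$.

\begin{definition}\label{d:cube}
A \emph{$k$-cube} is a family of marked characters $(\chi_u,R_u)$, indexed by $u\in\{0,1\}^k$ and with cocycles $\psi_u$, that has the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item There are $2k$ distinct primes $\fp_{i,0},\fp_{i,1}$, for $1\leq i\leq k$, and an ideal $\fa$, such that $\fd_{\chi_u}=\fa\,\fp_{1,u_1}\cdots\fp_{k,u_k}$ for all $u$.
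\item Each of the following is independent of $u$: the values $\chi_u(\gamma)$ and $\psi_u(\gamma)$ for $\gamma\in\Gamma$, the values $\psi_u(\tau_\fp)$ for $\fp\mid\fa$, and the values $\psi_u(\tau_{\fp_{i,u_i}})$ for $1\leq i\leq k$.
\item We have $\Nm\fd_{\chi_u}\leq(\Nm\fa)^2$ for all $u$.
\end{enumerate}
We call $\fa$ the \emph{base} of the cube, and we write $P_u=nR_u$.
\end{definition}

The characters in a cube are distinct. A face of a cube, obtained by fixing some of the coordinates $u_i$, is again a cube, and its base is a multiple of $\fa$.

By a \emph{sign pattern} we mean a function $u\mapsto\pm\prod_{i\in J}(-1)^{u_i}$, where $J\subset\{1,\dots,k\}$. Any function $f:\{0,1\}^k\to A[n]$ has a unique expansion
\[
f(u)=\sum_{I\subset\{1,\dots,k\}}\Big(\prod_{i\in I}u_i\Big)f_I,\qquad f_I\in A[n].
\]
Let $\cP$ be the group of functions $f$ such that $f_I\in2^{|I|-1}A[n]$ for every non-empty $I$. This definition is modelled on the cube groups of Host and Kra \cite{HK}. The next result is our version of Smith's relations.

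\begin{prop}\label{p:rel}
For any $k$-cube and any $\sigma\in G_F$, the function $u\mapsto\chi_u(\sigma)$ is a sign pattern and the function $u\mapsto\psi_u(\sigma)$ belongs to $\cP$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item as $\sigma$ varies, the tuple $(\chi_u(\sigma),\psi_u(\sigma))_u$ takes at most $2^{k+1}n^{2g(k+1)^j}$ values;
\item if $k\geq j+1$, then $\sigma\big(\sum_uR_u\big)=\sum_u\chi_u(\sigma)R_u$ for all $\sigma\in G_F$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\cP$ contains every function of a single coordinate, and it is stable under the pointwise action of $G_F$. We claim that it is also stable under multiplication by sign patterns. Since $(-1)^{u_i}=1-2u_i$, it is enough to check that $2u_if\in\cP$ for $f\in\cP$. The coefficient of $2u_if$ at $I$ is $0$ if $i\notin I$, and is $2f_I+2f_{I\setminus\{i\}}$ if $i\in I$. The latter belongs to $2^{|I|-1}A[n]$, which proves the claim.

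Let $K$ be obtained from $L$ by adjoining the fields cut out by the $\chi_u$, and then the coordinates of the $R_u$. The conjugates of $R_u$ lie in $\pm R_u+A[n]$, so $K/F$ is Galois. The Galois group of the second step embeds in a power of $A[n]$, so $[K:L]$ is a power of $2$. All the functions $\chi_u,\psi_u$ factor through $\Gal(K/F)$.

Consider the set of $\sigma\in\Gal(K/F)$ for which the first assertion of the proposition holds. By \eqref{eq:cocycle} and the first paragraph, it is closed under multiplication. It is therefore a subgroup, and we need only check the generators in Lemma~\ref{l:gen}. Let $\sigma$ be one of these. If $\sigma=\tau_{\fp_{i,e}}$ with $e\in\{0,1\}$, then (C2) and \eqref{eq:unram} show that $(\chi_u(\sigma),\psi_u(\sigma))$ depends only on $u_i$. For all the other generators they show that it is independent of $u$. This proves the first assertion.

There are $2^{k+1}$ sign patterns. If $f\in\cP$ then $f_I=0$ for $|I|>j$, and there are at most $(k+1)^j$ sets $I$ with $|I|\leq j$. Since $\#A[n]=n^{2g}$, this gives (i). Finally,
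\[
\sum_uf(u)=\sum_I2^{k-|I|}f_I\in2^{k-1}A[n]
\]
for $f\in\cP$. Hence $\sum_u\psi_u(\sigma)=0$ when $k\geq j+1$, which is (ii).
\end{proof}

\section{Combinatorial input}\label{s:comb}

We say that a cube is \emph{level} if $\max_u\hh(P_u)\leq2\min_u\hh(P_u)$. We say that it is \emph{$W$-spread} if the heights $\hh(P_u)$ at any two distinct vertices differ by a factor of at least $W$. The purpose of this section is to show that a set of characters which is not sparse contains cubes of one of these two kinds with arbitrarily large base.

\begin{prop}\label{p:count}
Let $k\geq1$ and $W\geq2$. Let $\cE\subset\cX$, and fix a marking $R_\chi$ of each $\chi\in\cE$. Suppose that the bases of the level $k$-cubes and the $W$-spread $k$-cubes in $\cE$ have bounded norm. Then
\[
\#(\cE\cap\cX(N))\ll\frac{N(\log\log N)^{4k}}{\log N}.
\]
\end{prop}

\subsection{Preliminaries}
The first lemma is essentially due to Erd\H{o}s \cite{Erdos}.

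\begin{lemma}\label{l:box}
Let $V_1,\dots,V_r$ be finite sets, each with at least $y$ elements. Suppose that $\cT\subset V_1\times\dots\times V_r$ contains no product of $r$ sets of size $s$. Then $\cT$ has density at most $(rs^2/y)^{1/s^r}$.
\end{lemma}

\begin{proof}
For $0\leq i\leq r$, choose $s$ elements from each of $V_1,\dots,V_i$ and one element from each remaining set, all uniformly and independently. Let $\rho_i$ be the probability that every tuple formed from these choices lies in $\cT$. Thus $\rho_0$ is the density of $\cT$. On conditioning on the choices outside $V_i$ and applying Jensen's inequality, we obtain $\rho_i\geq\rho_{i-1}^s$. Hence $\rho_r\geq\rho_0^{s^r}$. By hypothesis, the event defining $\rho_r$ can only occur if two choices from the same set coincide. Therefore $\rho_r\leq rs^2/y$.
\end{proof}

\begin{lemma}\label{l:canon}
For each $r\geq1$ there is an integer $s$ with the following property. For any function $\lambda$ on $\{1,\dots,s\}^r$, there are two-element sets $B_1,\dots,B_r\subset\{1,\dots,s\}$ and a set $I\subset\{1,\dots,r\}$ such that
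\begin{equation}\label{eq:canon}
\lambda(\mathbf x)=\lambda(\mathbf y)\iff x_i=y_i\text{ for all }i\in I,
\end{equation}
whenever $\mathbf x,\mathbf y\in B_1\times\dots\times B_r$.
\end{lemma}

\begin{proof}
We use the finite form of the canonical Ramsey theorem of Erd\H{o}s and Rado \cite{ER}. If $s$ is large in terms of $r$, it provides integers $t_1<\dots<t_{2r}$ in $\{1,\dots,s\}$ and a set $I$, such that \eqref{eq:canon} holds for all strictly increasing $r$-tuples with entries among the $t_i$. We take $B_i=\{t_{2i-1},t_{2i}\}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:count}}
Put $r=2k$, and let $s$ be as in Lemma~\ref{l:canon}. Fix an integer $w$ with $2^{w-1}\geq W$. Put
\[
C=n^{2g},\qquad z=(\log N)^{(r+C+1)s^r},
\]
and let $N$ be so large that $z$ exceeds the bound in the hypothesis. Write $\omega(\fd)$ for the number of prime factors of an ideal $\fd$, and $\omega_z(\fd)$ for the number of these with norm greater than $z$.

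\subsubsection*{Few large primes}
We first count the characters with $\omega_z(\fd_\chi)<2r$. Put $t=1/\log\log N$, and let $f(m)$ be the sum of $t^{\omega_z(\fd)}$ over the square-free ideals $\fd$ of norm $m$. Then $f$ is multiplicative and $0\leq f(p^\nu)\leq2^d$. By \cite[Theorem~01]{HT}, any such function satisfies
\[
\sum_{m\leq N}f(m)\ll_d\frac N{\log N}\sum_{m\leq N}\frac{f(m)}m.
\]
By Mertens' theorem for $F$, the sum on the right is $\ll(\log z)(\log N)^t\ll\log\log N$. The number of characters in question is therefore
\[
\ll t^{-(2r-1)}\frac{N\log\log N}{\log N}=\frac{N(\log\log N)^{4k}}{\log N}.
\]

\subsubsection*{Many large primes}
Fix a total order $\prec$ on the prime ideals that refines the order by norm. Let $\chi\in\cE\cap\cX(N)$ satisfy $\omega_z(\fd_\chi)\geq2r$. Let $\fp_1\prec\dots\prec\fp_r$ be the first $r$ prime factors of $\fd_\chi$ with norm greater than $z$, and write $\fd_\chi=\fb\,\fp_1\cdots\fp_r$. At least $r$ prime factors of $\fb$ come after $\fp_r$, so that
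\begin{equation}\label{eq:base}
\Nm\fb>z,\qquad\Nm\fd_\chi\leq(\Nm\fb)^2.
\end{equation}
Let $\psi$ be the cocycle of $R_\chi$, and put $\lambda(\chi)=\lfloor\log_2\hh(nR_\chi)\rfloor$. We define the \emph{type} of $\chi$ to consist of the following data:
\begin{itemize}
\item the ideal $\fb$, and the powers of two $Y_1,\dots,Y_r$ with $Y_i\leq\Nm\fp_i<2Y_i$;
\item the values $\chi(\gamma)$ and $\psi(\gamma)$ for $\gamma\in\Gamma$, the values $\psi(\tau_\fp)$ for $\fp\mid\fb$, and the tuple $(\psi(\tau_{\fp_1}),\dots,\psi(\tau_{\fp_r}))$;
\item the residue class of $\lambda(\chi)$ modulo $w$.
\end{itemize}
For given $\fb,Y_1,\dots,Y_r$ there are $O(C^{\omega(\fb)})$ types.

Fix a type, and let $\cT$ be the set of tuples $(\fp_1,\dots,\fp_r)$ that arise from it. Each tuple comes from $O(1)$ characters of this type, and we select one of them. In this way $\lambda$ becomes a function on $\cT$.

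We claim that $\cT$ contains no product of $r$ sets of size $s$. Otherwise, Lemma~\ref{l:canon} gives a product of two-element sets inside $\cT$ on which \eqref{eq:canon} holds. The $2r$ primes involved are distinct, because every tuple in $\cT$ is increasing. By \eqref{eq:base} and the definition of a type, the selected characters form an $r$-cube with base $\fb$.

If $|I|\geq k$, take a face on which $k$ of the coordinates in $I$ vary. The values of $\lambda$ on this face are distinct and congruent modulo $w$, so the face is $W$-spread. If $|I|<k$, take a face on which $k$ of the coordinates outside $I$ vary. Then $\lambda$ is constant on this face, so the face is level. In both cases the base has norm greater than $z$. This contradiction proves the claim.

There are at most $dY_i$ primes with norm in $[Y_i,2Y_i)$. We place them in a set $V_i$ with exactly $dY_i>z/2$ elements. Lemma~\ref{l:box} now gives
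\[
\#\cT\ll Y_1\cdots Y_r\,z^{-1/s^r}.
\]
We have $\Nm\fb\leq x$, where $x=N/(Y_1\cdots Y_r)$, and the sum of $C^{\omega(\fb)}$ over such square-free ideals is at most
\[
x\prod_{\Nm\fp\leq N}\left(1+\frac C{\Nm\fp}\right)\ll x(\log N)^C.
\]
There are $O((\log N)^r)$ choices for $Y_1,\dots,Y_r$. The total contribution from these characters is therefore
\[
\ll N(\log N)^{r+C}z^{-1/s^r}=\frac N{\log N}.
\]
This proves Proposition~\ref{p:count}.\qed

\section{Points of comparable height}\label{s:level}

\subsection{Two kinds of exceptional point}
We now begin the proof of Theorem~\ref{t:main}. It is enough to prove it with $2\ve$ in place of $\ve$, where $0<\ve<1$. A point $P\in A^\chi$ that violates the inequality then satisfies either
\begin{equation}\label{eq:first}
\delta_v(P,\alpha)\leq\exp(-\ve\hh(P))
\end{equation}
or
\begin{equation}\label{eq:second}
\ve\hh(P)\leq\log q(\chi).
\end{equation}
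Let $\cE_1$ be the set of characters that have a point of infinite order satisfying \eqref{eq:first}, and define $\cE_2$ in the same way from \eqref{eq:second}. We treat the two sets separately, choosing one such point $P_\chi$ for each character.

Fix $n=2^j$ such that
\begin{equation}\label{eq:n}
n\geq128d/\ve,
\end{equation}
and fix $\beta\in A(\Fb)$ with $n\beta=\alpha$. We take $\Omega$ so large that $A(\Omega)$ contains $\beta$ and $A[n]$. From now on, implied constants may depend on all the fixed data and on the dimension of the cube, but not on the characters or points in it.

For $\chi\in\cE_2$ we take any marking with $nR_\chi=P_\chi$. For $\cE_1$ we take one that is close to $\beta$. Multiplication by $n$ has an analytic inverse near the origin of $A(\Omega)$. Moreover, $P_\chi\to\alpha$ as $q(\chi)\to\infty$, by \eqref{eq:lower} and \eqref{eq:first}. After removing finitely many characters from $\cE_1$, we can therefore choose $R_\chi$ with $nR_\chi=P_\chi$ and
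\begin{equation}\label{eq:mark}
R_\chi=\beta+U_\chi,\qquad U_\chi\in A(\Omega),\qquad\|U_\chi\|_v\ll\exp(-\ve\hh(P_\chi)).
\end{equation}
The point $R_\chi$ is algebraic, since $P_\chi$ is.

\subsection{Level cubes}

\begin{lemma}\label{l:level}
Let $k\geq j+1$. The bases of the level $k$-cubes in $\cE_1$, and of those in $\cE_2$, have bounded norm.
\end{lemma}

\begin{proof}
On passing to a face we may assume that $k=j+1$, so that the cube has $2n$ vertices. Put $H=\min_u\hh(P_u)$. By \eqref{eq:lower}, it suffices to prove that $H=O(1)$.

The N\'eron--Tate pairing is invariant under $G_F$. Since the characters $\chi_u$ are distinct, the points $P_u$ are pairwise orthogonal. Hence the point $Q=\sum_uR_u$ satisfies
\begin{equation}\label{eq:hQ}
0<\hh(Q)=\frac1{n^2}\sum_u\hh(P_u)\leq\frac{4H}n.
\end{equation}
In particular $Q$ has infinite order. By Proposition~\ref{p:rel}(ii), we have
\begin{equation}\label{eq:conj}
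\sigma Q=\sum_u\chi_u(\sigma)R_u
\end{equation}
for all $\sigma\in G_F$.

Suppose that the cube lies in $\cE_1$. Two distinct quadratic characters disagree on half of $G_F$. Hence the sign pattern $u\mapsto\chi_u(\sigma)$ is non-constant for a set of $\sigma$ of measure at least $\frac12$. A non-constant sign pattern has sum zero. For these $\sigma$ the point $\beta$ therefore cancels in \eqref{eq:conj}, leaving $\sigma Q=\sum_u\chi_u(\sigma)U_{\chi_u}$. Thus $\|\sigma Q\|_v\ll e^{-\ve H}$, by \eqref{eq:lip} and \eqref{eq:mark}. Lemma~\ref{l:liou} and \eqref{eq:hQ} now give
\[
\frac{\ve H}2\leq\frac{4dH}n+O(1).
\]
It follows from \eqref{eq:n} that $H=O(1)$.

Suppose next that the cube lies in $\cE_2$. By \eqref{eq:conj}, the point $Q$ is defined over the compositum of the fields cut out by the $\chi_u$. If $\fp$ divides the base $\fa$, then $\chi_u(\tau_\fp)=-1$ for all $u$, and so $\tau_\fp\sigma Q=-\sigma Q$. Combining \eqref{eq:second}, (C3), Lemma~\ref{l:ram} and \eqref{eq:hQ}, we obtain
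\[
\ve H\leq2\log\Nm\fa+O(1)\leq\frac{64dH}n+O(1).
\]
Again \eqref{eq:n} shows that $H=O(1)$.
\end{proof}

\begin{lemma}\label{l:E2}
The set $\cE_2$ is sparse.
\end{lemma}

\begin{proof}
For any cube in $\cE_2$ with base $\fa$, it follows from \eqref{eq:lower}, \eqref{eq:second} and (C3) that
\[
\frac{\log\Nm\fa}{8d}-O(1)\leq\hh(P_u)\leq\frac{2\log\Nm\fa}\ve+O(1)
\]
for all $u$. If the cube is $W$-spread with $W=17d/\ve$, then $\Nm\fa$ must be bounded. In view of Lemma~\ref{l:level}, we may apply Proposition~\ref{p:count} with $k=j+1$.
\end{proof}

\section{Points of widely separated height}\label{s:spread}

\subsection{Preliminaries}
It remains to deal with the spread cubes in $\cE_1$. Let $r_1,\dots,r_m$ be positive integers. For $\mathbf i\in\Z_{\geq0}^m$ we write
\[
|\mathbf i|=\frac{i_1}{r_1}+\dots+\frac{i_m}{r_m},\qquad
\partial_{\mathbf i}=\prod_{l=1}^m\frac1{i_l!}\frac{\partial^{i_l}}{\partial x_l^{i_l}}.
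\]
The \emph{index} of a non-zero polynomial $f$ at a point $\xi$ is the least value of $|\mathbf i|$ for which $\partial_{\mathbf i}f(\xi)\neq0$. We write $h(f)$ for the projective height of the coefficient vector of $f$. We need Roth's lemma for algebraic points of arbitrary degree.

\begin{lemma}[{\cite[Lemma~6.3.7]{BG}}]\label{l:roth}
Let $f\in\overline\Q[x_1,\dots,x_m]$ be non-zero, with degree at most $r_l$ in $x_l$. Let $\xi\in\overline\Q^m$ and $0<\rho\leq\frac12$. Suppose that $r_{l+1}\leq\rho r_l$ for $l<m$, and that
\[
\min_lr_lh(\xi_l)\geq\rho^{-1}\big(h(f)+4mr_1\big).
\]
Then the index of $f$ at $\xi$ is at most $2m\rho^{1/2^{m-1}}$.
\end{lemma}

The next result is proved by Roth's method \cite{Roth}, applied to all conjugates at once as in the work of Wirsing \cite{Wirsing}. It matters to us that $m$ variables can accommodate exponentially many targets. This feature is familiar from quantitative forms of Roth's theorem, such as \cite{BvdP}.

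\begin{prop}\label{p:roth}
For each $m\geq1$ there is a constant $W_0=W_0(m)\geq2$ with the following property. Let $\cZ\subset\Fb^m$ be stable under $\Gal(\Fb/\Q)$, with $\#\cZ\leq2^m$. Let $\xi\in\Fb^m$ satisfy $h(\xi_{l+1})\geq W_0h(\xi_l)$ for $l<m$. Suppose that for each $\sigma\in G_F$ there exists $\theta\in\cZ$ such that
\begin{equation}\label{eq:approx}
|\sigma\xi_l-\theta_l|_v\leq\exp(-25d\,h(\xi_l))\qquad(1\leq l\leq m).
\end{equation}
Then $h(\xi_1)$ is bounded in terms of $F$, $v$, $m$ and $\cZ$.
\end{prop}

\begin{proof}
In this proof the implied constants depend only on $F,v,m$ and $\cZ$. Put $\rho=48^{-2^{m-1}}$ and $W_0=2/\rho$. We may assume that $h(\xi_1)$ is large. Let $T$ be a parameter, which will tend to infinity with $\xi$ fixed, and put
\[
r_l=\lfloor T/h(\xi_l)\rfloor.
\]
For large $T$ we have $r_{l+1}\leq\rho r_l$ and $T-h(\xi_m)\leq r_lh(\xi_l)\leq T$.

We first construct a non-zero $f\in\Z[x_1,\dots,x_m]$, with degree at most $r_l$ in $x_l$, that has index at least $m/12$ at each point of $\cZ$. As $T\to\infty$, the number of $\mathbf i$ with $|\mathbf i|<m/12$ is
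\[
(1+o(1))\frac{(m/12)^m}{m!}\,r_1\cdots r_m\leq(1+o(1))\Big(\frac e{12}\Big)^mr_1\cdots r_m.
\]
It is enough to impose the condition $\partial_{\mathbf i}f(\theta)=0$ for one $\theta$ in each Galois orbit. We clear denominators and expand in an integral basis of $\Q(\theta)$. The condition becomes $[\Q(\theta):\Q]$ linear equations in the coefficients of $f$, with integer entries of size $\exp(O(r_1))$. The degrees $[\Q(\theta):\Q]$ add up to $\#\cZ\leq2^m$. Since $e/6<\frac12$, the number of equations is less than half the number of unknowns when $T$ is large. By Siegel's lemma, there is a non-zero solution $f$ whose coefficients have size $\exp(O(r_1))$.

Thus $h(f)+4mr_1\ll T/h(\xi_1)$. As $h(\xi_1)$ is large, Lemma~\ref{l:roth} shows that the index of $f$ at $\xi$ is at most $m/24$. Hence there is a derivative $f^*=\partial_{\mathbf i}f$, with $|\mathbf i|\leq m/24$, such that
\[
y=f^*(\xi)\neq0.
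\]
The polynomial $f^*$ has integer coefficients of size $\exp(O(r_1))$, and has index at least $m/24$ at each point of $\cZ$. In particular,
\begin{equation}\label{eq:hy}
h(y)\leq\sum_lr_lh(\xi_l)+O(r_1)\leq mT+O(r_1).
\end{equation}

Let $\sigma\in G_F$, and expand $\sigma y=f^*(\sigma\xi)$ about the point $\theta$ in \eqref{eq:approx}. There are $\exp(O(r_1))$ terms, and each Taylor coefficient has $v$-adic size at most $\exp(O(r_1))$. Only multi-indices with $|\mathbf i|\geq m/24$ occur, and for these
\[
\sum_li_lh(\xi_l)\geq|\mathbf i|\min_lr_lh(\xi_l)\geq\frac m{24}\big(T-h(\xi_m)\big).
\]
Therefore
\[
\log|\sigma y|_v\leq-\frac{25}{24}dm\big(T-h(\xi_m)\big)+O(r_1),
\]
for every $\sigma\in G_F$. Lemma~\ref{l:liou} and \eqref{eq:hy} now give
\[
\frac{25}{24}dm\big(T-h(\xi_m)\big)\leq dmT+O\left(\frac T{h(\xi_1)}\right).
\]
On dividing by $T$ and letting $T\to\infty$, we conclude that $h(\xi_1)=O(1)$.
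\end{proof}

\subsection{Spread cubes}

\begin{lemma}\label{l:spread}
There exist $k\geq j+1$ and $W\geq2$ such that the bases of the $W$-spread $k$-cubes in $\cE_1$ have bounded norm.
\end{lemma}

\begin{proof}
Let $\cB$ be the finite set $\{\pm\beta\}+A[n]$. Choose a basis $\Lambda_0,\dots,\Lambda_M$ for the linear forms on $\PP^M$ over $F$, such that $\Lambda_0$ does not vanish at any point of $\cB$. Put $\phi_l=\Lambda_l/\Lambda_0$. For any $R\in A(\Fb)$ with $\Lambda_0(R)\neq0$, we have
\begin{equation}\label{eq:coord}
\frac{\hh(R)}M-O(1)\leq\max_{1\leq l\leq M}h(\phi_l(R))\leq\hh(R)+O(1).
\end{equation}
Let $\Theta$ be the finite set of values taken by $\phi_1,\dots,\phi_M$ on $\cB$, and let $d'=[\Q(\Theta):\Q]$. None of this depends on $k$. We may therefore fix $k\geq j+1$ so large that
\begin{equation}\label{eq:k}
d'\cdot2^{k+1}n^{2g(k+1)^j}\leq2^{2^k}.
\end{equation}
Put $m=2^k$ and $W=4MW_0(m)$.

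Consider a $W$-spread $k$-cube in $\cE_1$ whose base has large norm. By \eqref{eq:lower}, all the heights $\hh(P_u)$ are large. By \eqref{eq:mark}, each $R_u$ is close to $\beta$, and so $\Lambda_0(R_u)\neq0$. For each $u$, let $\varphi_u$ be a function $\phi_l$ that attains the maximum in \eqref{eq:coord} for $R=R_u$. Put $\xi_u=\varphi_u(R_u)$. Then
\begin{equation}\label{eq:hxi}
\frac{\hh(P_u)}{2Mn^2}\leq h(\xi_u)\leq\frac{2\hh(P_u)}{n^2}.
\end{equation}
If the vertices are listed in increasing order of $\hh(P_u)$, then each height $h(\xi_u)$ is at least $W_0$ times the previous one.

For $\sigma\in G_F$ we have
\[
\sigma R_u=b_u(\sigma)+\chi_u(\sigma)U_{\chi_u},\qquad\text{where}\quad b_u(\sigma)=\chi_u(\sigma)\beta+\psi_u(\sigma)\in\cB.
\]
The function $\varphi_u$ is defined over $F$, and is analytic near each point of $\cB$. Hence \eqref{eq:lip} and \eqref{eq:mark} give
\[
\big|\sigma\xi_u-\varphi_u(b_u(\sigma))\big|_v\ll\exp(-\ve\hh(P_u)).
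\]
By \eqref{eq:hxi} and \eqref{eq:n}, we have $\ve\hh(P_u)\geq\frac12\ve n^2h(\xi_u)\geq64d\,h(\xi_u)$. Since the heights are large, \eqref{eq:approx} holds with $\theta=(\varphi_u(b_u(\sigma)))_u$.

Let $\cZ$ consist of these tuples $\theta$, for all $\sigma\in G_F$, together with their conjugates over $\Q$. Each tuple lies in $\Theta^m$, and so has at most $d'$ conjugates. Proposition~\ref{p:rel}(i) and \eqref{eq:k} show that $\#\cZ\leq2^m$. Moreover, as $\Theta$ is finite, only finitely many sets $\cZ$ arise when the cube varies. Proposition~\ref{p:roth} therefore gives $\min_uh(\xi_u)=O(1)$. By \eqref{eq:hxi} and \eqref{eq:lower}, the base has bounded norm.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $k$ and $W$ as in Lemma~\ref{l:spread}. By that lemma and Lemma~\ref{l:level}, the set $\cE_1$ satisfies the hypothesis of Proposition~\ref{p:count}, and so it is sparse. The set $\cE_2$ is sparse by Lemma~\ref{l:E2}. All but finitely many of the characters for which the theorem fails lie in $\cE_1\cup\cE_2$, and the result follows.
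\end{proof}

\begin{thebibliography}{99}

\bibitem{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}. New Mathematical Monographs \textbf{4}, Cambridge University Press, 2006.

\bibitem{BvdP}
E.~Bombieri and A.~J. van der Poorten, Some quantitative results related to Roth's theorem. \emph{J. Austral. Math. Soc. Ser. A} \textbf{45} (1988), 233--248.

\bibitem{BC}
T.~Browning and S.~Chan, Almost all quadratic twists of an elliptic curve have no integral points. \texttt{arXiv:2401.04375}.

\bibitem{Chan}
S.~Chan, The average number of integral points on the congruent number curves. \texttt{arXiv:2112.01615}.

\bibitem{Choi}
S.~Choi, Moments of the number of integral points on quadratic twists of elliptic curves. \emph{Preprint}, 2026. \texttt{arXiv:2612.01601}.

\bibitem{Erdos}
P.~Erd\H{o}s, On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.} \textbf{2} (1964), 183--190.

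\bibitem{ER}
P.~Erd\H{o}s and R.~Rado, A combinatorial theorem. \emph{J. London Math. Soc.} \textbf{25} (1950), 249--255.

\bibitem{EMW}
G.~Everest, G.~McLaren and T.~Ward, Primitive divisors of elliptic divisibility sequences. \emph{J. Number Theory} \textbf{118} (2006), 71--89.

\bibitem{Faltings}
G.~Faltings, Diophantine approximation on abelian varieties. \emph{Ann. of Math.} \textbf{133} (1991), 549--576.

\bibitem{Granville}
A.~Granville, Rational and integral points on quadratic twists of a given hyperelliptic curve. \emph{Int. Math. Res. Not. IMRN} (2007), no.~8, Art.~ID 027.

\bibitem{HT}
R.~R. Hall and G.~Tenenbaum, \emph{Divisors}. Cambridge Tracts in Mathematics \textbf{90}, Cambridge University Press, 1988.

\bibitem{HK}
B.~Host and B.~Kra, Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} \textbf{161} (2005), 397--488.

\bibitem{IS}
P.~Ingram and J.~H. Silverman, Uniform estimates for primitive divisors in elliptic divisibility sequences. In \emph{Number theory, analysis and geometry}, 243--271, Springer, 2012.

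\bibitem{KS}
M.~Khawaja and S.~Siksek, New algebraic points on curves. \emph{Preprint}, 2025. \texttt{arXiv:2511.15635}.

\bibitem{LB}
P.~Le~Boudec, Height of rational points on quadratic twists of a given elliptic curve. \texttt{arXiv:1404.7738}.

\bibitem{Goldfeld}
OpenAI, Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves. \emph{Preprint}, 2026. \texttt{github.com/openai/math}.

\bibitem{Roth}
K.~F. Roth, Rational approximations to algebraic numbers. \emph{Mathematika} \textbf{2} (1955), 1--20.

\bibitem{Serre}
J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}. 3rd ed., Vieweg, 1997.

\bibitem{SilQ}
J.~H. Silverman, A quantitative version of Siegel's theorem: integral points on elliptic curves and Catalan curves. \emph{J. reine angew. Math.} \textbf{378} (1987), 60--100.

\bibitem{SilW}
J.~H. Silverman, Wieferich's criterion and the $abc$-conjecture. \emph{J. Number Theory} \textbf{30} (1988), 226--237.

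\bibitem{AEC}
J.~H. Silverman, \emph{The arithmetic of elliptic curves}. 2nd ed., Springer, 2009.

\bibitem{Smith}
A.~Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. \emph{Preprint}, 2017. \texttt{arXiv:1702.02325}.

\bibitem{Wirsing}
E.~Wirsing, On approximations of algebraic numbers by algebraic numbers of bounded degree. \emph{Proc. Sympos. Pure Math.} \textbf{20}, 213--247, Amer. Math. Soc., 1971.

\end{thebibliography}
\end{document}
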